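# Gammoids have quadratic presentations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A gammoid is a contraction of a transversal matroid. We prove that every gammoid of rank $r$ on $n$ elements arises by contracting at most $r(n-r)$ elements, and that this order of magnitude is optimal. The best previous bound, due to Kratsch and Wahlström, was cubic. For valuated gammoids with integer presentations we prove the bound $(\Delta+1)\,r(n-r)$, where $\Delta$ is the spread of the finite Plücker coordinates.

Both results come from a sharp theorem about arbitrary digraphs: the closest minimum cuts between subsets of $S$ and subsets of $T$ together contain at most $(|S|-1)|T|$ vertices outside $S$. This gives exact vertex cut sparsifiers of optimal size $O(k^2)$ for $k$ terminals, extending a result known for acyclic digraphs to all digraphs.

## 1. Introduction

### The problem

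Let $\mathbb T=\mathbb R\cup\{\infty\}$. The tropical Stiefel map $\pi$ sends a matrix over $\mathbb T$ to its vector of tropical maximal minors [FR]. Thus $\pi(M)(J)$ is the minimum weight of a perfect matching between the rows of $M$ and the columns in $J$. The image of $\pi$ consists of the transversal valuated matroids, and Fink and Olarte [FO] described all their presentations.

Transversal valuated matroids are not closed under contraction or duality. Their contractions are the *valuated gammoids* [FO, §8.1], which form the smallest complete class of valuated matroids [HLSV]. Explicitly, let $\mu$ be a valuated matroid of rank $r$ on an $n$-element set $E$. A *presentation of $\mu$ with $h$ hidden columns* is a matrix $M$ over $\mathbb T$, with $r+h$ rows and column set $E\sqcup W$, where $|W|=h$ and

$$\mu(J)=\pi(M)(J\cup W)+\text{constant}\qquad\text{for all }J\in\tbinom Er .$$

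The valuated gammoids are the valuated matroids that have such a presentation. Ordinary gammoids are those presented by matrices with entries in $\{0,\infty\}$.

The definition places no bound on $h$. The first question about presentations of gammoids is therefore how many hidden columns are needed. For ordinary gammoids this is equivalent to asking how many vertices a representing digraph needs [IP].

### Previous results

Kratsch and Wahlström [KW] proved their cut-covering lemma in 2012. For vertex sets $S,T$ in a digraph, it gives a set of $O(|S||T|\rho)$ vertices containing a minimum $A$–$B$ vertex cut for all $A\subseteq S$ and $B\subseteq T$. Here $\rho$ is the size of a minimum $S$–$T$ cut. It follows that every gammoid has a representing digraph with at most $r^2n+r+n$ vertices [A]. They also gave a quadratic lower bound.

He, Li and Wahlström [HLW] proved a quadratic upper bound for acyclic digraphs. Koana and Kumabe [KK] recently derandomized the cubic construction. For general digraphs, and even for undirected edge cuts, the best size bound has remained cubic [ESW, Table 1].

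In the valuated setting, Husić, Loho, Smith and Végh [HLSV] raised the problem of finding concise network representations in the spirit of [KW]. I know of no earlier explicit bound on $h$ for valuated gammoids.

### New results

The *spread* of $\mu$ is the difference between its largest and smallest finite values. A presentation is *integral* if its finite entries are integers.

**Theorem A.**

1. Every gammoid of rank $r$ on $n$ elements has a presentation with at most $r(n-r)$ hidden columns.
2. More generally, let $\mu$ be a valuated gammoid of rank $r$ on $n$ elements, with spread $\Delta$. If $\mu$ has an integral presentation, then it has one with at most $(\Delta+1)\,r(n-r)$ hidden columns.
3. For all $r\le n$, some gammoid of rank $r$ on $n$ elements requires at least $\lfloor r/2\rfloor\lfloor (n-r)/2\rfloor-r$ hidden columns.

So the worst case for gammoids is $\Theta(r(n-r))$ whenever $r\ge2$ and $n-r\ge8$. The upper bound is the dimension of the Grassmannian. Applying part 1 to the dual shows that every gammoid is a restriction of a strict gammoid on at most $n+r(n-r)$ elements. Parts 1 and 2 are new; part 3 uses the example of Kratsch and Wahlström.

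The main work is a theorem about cuts. Digraphs are finite, and paths may have length zero. An *$A$–$B$ separator* is a vertex set meeting every directed path from $A$ to $B$. It may contain vertices of $A\cup B$. A minimum $A$–$B$ separator $C$ is *closest* if it is the only $A$–$C$ separator of size at most $|C|$. A closest minimum separator always exists (Lemma 1).

**Theorem B.** Let $D$ be any digraph. For each $i$ in an index set, let $C_i$ be a closest minimum $A_i$–$B_i$ separator. Put

$$P=\Big\{(s,t)\in\bigcup_i A_i\times B_i:\ t\text{ is reachable from }s\Big\},$$

and let $T_P$ be the set of second coordinates of pairs in $P$. Then

$$\Big|\bigcup_i\,(C_i\setminus A_i)\Big|\le |P|-|T_P| .$$

In particular, for nonempty vertex sets $S,T$, the closest minimum $A$–$B$ separators with $A\subseteq S$ and $B\subseteq T$ together contain at most $(|S|-1)|T|$ vertices outside $S$.

The last bound is attained for all values of $|S|$ and $|T|$. A set of at most $|S||T|$ vertices containing all these vertices can be found in randomized polynomial time (Proposition 5).

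Next give the arcs weights. Let $A\subseteq S$ and $B\subseteq T$ have equal size, and let $Z\supseteq S\cup T$. A *$Z$-linking* from $A$ onto $B$ is a family of $|A|$ walks, with initial vertices $A$ and final vertices $B$, that together visit each vertex of $Z$ at most once. Let $c_Z(A,B)$ be the minimum weight of a $Z$-linking, or $\infty$ if there is none. When $Z$ is the whole vertex set, we say *linking* and write $c(A,B)$. Clearly $c_Z\le c_{Z'}\le c$ for $Z\subseteq Z'$.

**Theorem C.** Let $D$ have nonnegative integer arc weights, and let $H\ge1$ be an integer. There is a set $Z\supseteq S\cup T$ with $|Z\setminus(S\cup T)|\le H|S||T|$ such that

$$\min\{c_Z(A,B),H\}=\min\{c(A,B),H\}$$

for all $A\subseteq S$ and $B\subseteq T$ of equal size.

For even $|S|$ and $|T|$ this is tight within a factor of $4$. The method also gives the following.

**Theorem D.** Let $G$ be an undirected graph with $k$ terminals of total degree $\kappa$.

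1. Some set of at most $\kappa^2$ edges contains a minimum edge cut between every two disjoint sets of terminals.
2. For each $m\ge2$, some set of at most $k+k^m$ vertices contains a minimum vertex multiway cut for every $m$ disjoint sets of terminals. Here cuts may contain terminals.

The previous bounds were $O(\kappa^3)$ and $O(k^{m+1})$ [KW; ESW, Table 1]. Part 1 matches the quadratic lower bound of [HLW].

### The idea

Following Lovász [L] and [KW], we assign a tensor to each vertex and seek a linear functional that singles out a given cut vertex. Kratsch and Wahlström use three tensor factors: one for each side of the cut, and one for the other vertices of the cut. He, Li and Wahlström use two factors. Their functional does not vanish on one side of the cut, and they compensate with a topological order.

We use two factors as they do, but replace the order by a valuation. In the second factor, every arc is multiplied by an infinitesimal $\varepsilon$. The unwanted values then have positive valuation, whether or not the digraph has cycles. The matrix of functionals against tensors becomes the identity modulo $\varepsilon$.

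## 2. Two linear tests

Fix a digraph $D$ on a vertex set $V$. For $v\in V$, let $D+v'$ be obtained by adding a vertex $v'$ with the same in-neighbours as $v$ and no outgoing arcs. "Disjoint" always means vertex-disjoint.

The first two lemmas are standard [KW, M, IP]. We include their proofs.

**Lemma 1.** For all $A,B\subseteq V$ there is a closest minimum $A$–$B$ separator. Any such separator $C$ has the following properties.

- (a) There are $|C|$ disjoint paths from $C$ to $B$.
- (b) For each $v\in C\setminus A$, there are $|C|+1$ disjoint paths from $A$ to $C\cup\{v'\}$ in $D+v'$.

*Proof.* For a minimum separator $C$, let $X(C)$ be the set of vertices reachable from $A\setminus C$ in $D-C$. Writing $N^+$ for the set of out-neighbours, we have

$$C=\big(A\cup N^+(X(C))\big)\setminus X(C),\tag{1}$$

because the right side is a separator contained in $C$.

Choose $C$ with $X(C)$ minimal under inclusion. Let $C'$ be an $A$–$C$ separator with $|C'|\le|C|$. Then $C'$ is a minimum $A$–$B$ separator. A path from $A$ that avoids $C'$ also avoids $C$, so $X(C')\subseteq X(C)$. Equality follows, and (1) gives $C'=C$. Thus $C$ is closest.

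For (a), Menger's theorem gives $|C|$ disjoint $A$–$B$ paths. Each contains exactly one vertex of $C$. Take their final segments.

If (b) fails, Menger's theorem gives a set $C'$ of size at most $|C|$ separating $A$ from $C\cup\{v'\}$. Since $C$ is closest, $C'\setminus\{v'\}=C$, and hence $C'=C$. By (1), $v$ has an in-neighbour in $X(C)$. So some path from $A$ to $v'$ avoids $C$, a contradiction. ∎

Let $\Lambda$ and $\Lambda'$ be $V\times V$ matrices whose $(f,g)$ entries are indeterminates when $f\to g$ is an arc, and zero otherwise. All these indeterminates are independent. Let $F$ be the field they generate over $\mathbb Q$, and put

$$\mathcal O=F[[\varepsilon]],\qquad K=F((\varepsilon)).$$

Define

$$U=(I-\Lambda)^{-1},\qquad Q=U\Lambda',\qquad R=(I-\varepsilon\Lambda)^{-1}.$$

The matrices $U$ and $Q$ have entries in $F$, so they do not involve $\varepsilon$. The matrix $R$ has entries in $\mathcal O$. Expanding the inverses as power series shows that the $(f,g)$ entry of each of $U,Q,R$ is zero unless $g$ is reachable from $f$.

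**Lemma 2.** If there are disjoint paths with initial vertices $A'$ and final vertices $B'$, then $\det U_{A',B'}\ne0$ and $\det R_{A',B'}\ne0$.

*Proof.* Specialize the indeterminates of $\Lambda$ to $1$ on the arcs of the paths and to $0$ elsewhere. Then $\Lambda$ becomes nilpotent and $U_{A',B'}$ becomes a permutation matrix. So its determinant is a nonzero rational function. Substituting $\varepsilon\Lambda$ for $\Lambda$ gives the claim for $R$. ∎

The first test vanishes exactly on one side of a cut.

**Lemma 3.** Let $v\in C$, and suppose there are $|C|+1$ disjoint paths from $A$ to $C\cup\{v'\}$ in $D+v'$. Let $Y$ be the set of vertices of $D-C$ that are not reachable from $A\setminus C$ in $D-C$. Then there is a row vector $a\in F^V$, supported on $A$, such that

$$(aQ)_v=1,\qquad (aQ)_f=0\quad(f\in Y),\qquad (aU)_f=0\quad(f\in C\cup Y).$$

*Proof.* Label each arc $g\to v'$ of $D+v'$ by $\Lambda'_{gv}$. In the rows indexed by $V$, the analogue of $U$ for $D+v'$ is $U$ with column $v$ of $Q$ appended. By Lemma 2 applied to $D+v'$, the columns of $U$ indexed by $C$ and column $v$ of $Q$ are linearly independent on the rows $A$. So we can choose $a$, supported on $A$, with $(aU)_C=0$ and $(aQ)_v=1$.

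Put $\alpha=aU$, so that $\alpha=a+\alpha\Lambda$. We have $a_Y=0$, and every in-neighbour of a vertex of $Y$ lies in $Y\cup C$. Hence

$$\alpha_Y(I-\Lambda_{Y,Y})=0 .$$

The determinant of $I-\Lambda_{Y,Y}$ has constant term $1$, so $\alpha_Y=0$. For $f\in Y$ it follows that $(aQ)_f=\sum_{g\to f}\alpha_g\Lambda'_{gf}=0$. ∎

The second test distinguishes the vertices within a cut, and vanishes modulo $\varepsilon$ on the other side.

**Lemma 4.** Let $v\in C$, and suppose there are $|C|$ disjoint paths from $C$ to $B$. Let $X$ be the set of vertices of $D-C$ that cannot reach $B\setminus C$ in $D-C$. Then there is a column vector $b\in K^V$, supported on $B$, such that

$$(Rb)_v=1,\qquad (Rb)_f=0\quad(f\in C\setminus\{v\}),\qquad (Rb)_f\in\varepsilon\mathcal O\quad(f\in X).$$

*Proof.* By Lemma 2, $R_{C,B}$ has full row rank. So we can choose $b$, supported on $B$, that gives the required values on $C$.

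Put $\beta=Rb$, so that $\beta=b+\varepsilon\Lambda\beta$. We have $b_X=0$, and every out-neighbour of a vertex of $X$ lies in $X\cup C$. Hence

$$(I-\varepsilon\Lambda_{X,X})\,\beta_X=\varepsilon\,\Lambda_{X,C}\,\beta_C .$$

The matrix on the left is invertible over $\mathcal O$, and the entries of $\beta_C$ are $0$ or $1$. Therefore every entry of $\beta_X$ lies in $\varepsilon\mathcal O$. ∎

The vector $Rb$ may have poles of high order outside $X\cup C$. This will do no harm, because there the first test is exactly zero.

## 3. Proof of Theorem B

Let $Z=\bigcup_i(C_i\setminus A_i)$. For each vertex $f$, define $\tau_f\in\mathcal O^P$ by

$$\tau_f(s,t)=Q_{sf}\,R_{ft}.$$

Fix $v\in Z$, and choose $(A,B,C)=(A_i,B_i,C_i)$ with $v\in C\setminus A$. By Lemma 1, Lemmas 3 and 4 both apply. They give vectors $a,b$ and sets $Y,X$. Since $C$ separates $A$ from $B$,

$$V=X\cup C\cup Y\qquad\text{and}\qquad B\subseteq C\cup Y .$$

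Define a linear functional on $K^P$ by

$$\varphi_v(y)=\sum_{(s,t)\in P}a_s\,y(s,t)\,b_t .$$

If $(s,t)\in(A\times B)\setminus P$, then $t$ is not reachable from $s$, so $Q_{sf}R_{ft}=0$ for all $f$. Consequently

$$\varphi_v(\tau_f)=(aQ)_f\,(Rb)_f .$$

This equals $1$ for $f=v$. It is zero on $Y$ by Lemma 3, and zero on $C\setminus\{v\}$ by Lemma 4. For $f\in X$, the first factor lies in $F$ and the second in $\varepsilon\mathcal O$. Thus

$$\varphi_v(\tau_v)=1,\qquad \varphi_v(\tau_f)\in\varepsilon\mathcal O\quad\text{for every }f\in V\setminus\{v\}.\tag{2}$$

The matrix $(\varphi_v(\tau_f))_{v,f\in Z}$ has entries in $\mathcal O$ and is the identity modulo $\varepsilon$. It is therefore invertible, and the functionals $\varphi_v$ are linearly independent. This already gives $|Z|\le|P|$.

For the sharp bound, define $\sigma_t\in K^P$ for $t\in T_P$ by

$$\sigma_t(s,t')=\begin{cases}U_{st}&\text{if }t'=t,\\0&\text{otherwise.}\end{cases}$$

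These vectors are nonzero by Lemma 2 and have disjoint supports, so they are linearly independent. With $a,b$ as above,

$$\varphi_v(\sigma_t)=(aU)_t\,b_t .$$

If $t\notin B$, then $b_t=0$. If $t\in B$, then $(aU)_t=0$ by Lemma 3. So the $|Z|$ independent functionals $\varphi_v$ all vanish on a subspace of dimension $|T_P|$. Hence $|Z|\le|P|-|T_P|$.

When $P\subseteq S\times T$, we have $|P|-|T_P|\le(|S|-1)|T_P|\le(|S|-1)|T|$. ∎

**Sharpness.** Let $S=\{s_1,\dots,s_p\}$ with $p\ge2$. For each $t\in T$, take a path $z_{t,2}\to\dots\to z_{t,p}\to t$ through new vertices. Add the arcs $s_1\to z_{t,2}$ and $s_j\to z_{t,j}$ for $2\le j\le p$. Then $\{z_{t,j}\}$ is the closest minimum $\{s_1,s_j\}$–$\{t\}$ separator. There are $(|S|-1)|T|$ such vertices.

**Proposition 5.** Given a digraph on $N$ vertices and vertex sets $S,T$, a randomized polynomial-time algorithm finds a set $Z^*$ of at most $|S||T|$ vertices with the following property. With probability at least $1-2^{-N}$, every closest minimum $A$–$B$ separator with $A\subseteq S$ and $B\subseteq T$ lies in $A\cup Z^*$.

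*Proof.* The proof of (2) uses the independence of the indeterminates only to ensure that certain determinants are nonzero. These are principal minors of $I-\Lambda$, minors of $[\,U\mid Q\,]$, and minors of $R$. A minor of $R$ is nonzero if the corresponding minor of $U$ is, as one sees by setting $\varepsilon=1$.

After clearing denominators, it therefore suffices to avoid the zeros of at most $2^N+8^N$ nonzero polynomials, each of degree at most $N^2$. Substitute independent uniform integers from $\{1,\dots,N^2\,2^{4N+1}\}$ for the indeterminates. By the Schwartz–Zippel lemma, with probability at least $1-2^{-N}$ all the functionals in (2) exist with $F=\mathbb Q$. (If $I-\Lambda$ is singular, output the empty set.)

Form the matrix with rows $\tau_f$, indexing its columns by all of $S\times T$. Perform Gaussian elimination as follows. Among the remaining rows, choose a nonzero entry of least $\varepsilon$-adic valuation. Use its row to clear that column in the other remaining rows, then set the pivot row aside. Stop when all remaining rows are zero. Let $Z^*$ index the pivot rows, so that $|Z^*|\le|S||T|$.

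All intermediate entries are ratios of minors of the original matrix. They are elements of $\mathbb Q(\varepsilon)$ of polynomial degree and bit length, so the elimination takes polynomial time.

Every multiplier in the elimination lies in $\mathcal O$. Hence every $\tau_v$ is an $\mathcal O$-linear combination of the $\tau_f$ with $f\in Z^*$. Suppose a vertex $v\in C\setminus A$ of a closest minimum separator were outside $Z^*$. Applying $\varphi_v$ to this combination would give $1\in\varepsilon\mathcal O$ by (2), which is false. ∎

## 4. Proof of Theorem C

We apply Theorem B to the time-expanded network of Ford and Fulkerson [FF]. Write $w$ for the arc weights. For a finite interval $J$ of integers, let $D_J$ be the digraph on $V\times J$ with an arc

$$(u,\theta)\to(v,\theta+w(u,v))$$

whenever $u\to v$ is an arc of $D$ and both times lie in $J$.

Let $J_0=\{0,\dots,H-1\}$. For each $A\subseteq S$ and $B\subseteq T$, choose a closest minimum separator $C(A,B)$ from $A\times J_0$ to $B\times J_0$ in $D_{J_0}$. Let $Z$ consist of $S\cup T$ and the projections to $V$ of all these separators. Put $Z_0=Z\setminus(S\cup T)$.

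**Step 1: the size of $Z_0$.** Let $L\ge H$ and $J=\{0,\dots,L-1\}$. Time never decreases along an arc, so a path whose ends lie in a time interval stays in that interval. Hence, for $0\le\theta\le L-H$, the translate of $C(A,B)$ by $\theta$ is a closest minimum separator from $A\times(J_0+\theta)$ to $B\times(J_0+\theta)$ in $D_J$.

Apply Theorem B to all these translates. Each vertex of $Z_0$ contributes at least $L-H+1$ distinct vertices to the union. Every pair in $P$ has the form $((s,\theta),(t,\theta'))$ with $0\le\theta'-\theta<H$. Therefore

$$|Z_0|\,(L-H+1)\le L\,H\,|S||T|.$$

Letting $L\to\infty$ gives $|Z_0|\le H|S||T|$.

**Step 2: the size of one separator.** Fix $A,B$ with $|A|=|B|=q$, and put

$$\Phi=\max\big\{H|A'|-c(A',B'):\ A'\subseteq A,\ B'\subseteq B,\ |A'|=|B'|\big\}.$$

We claim that $|C(A,B)|\le\Phi$. This is the Ford–Fulkerson bound for flows over time, and we recall its proof.

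Computing $\Phi$ is a minimum-cost flow problem with integer costs and unit vertex capacities. By integral duality for minimum-cost flows [S, Ch. 12], there are nonnegative integers $\lambda_v$ with $\sum_v\lambda_v=\Phi$ and

$$w(\gamma)+\sum_{v\in\gamma}\lambda_v\ge H\qquad\text{for every }A\text{–}B\text{ path }\gamma .$$

Let $d(v)$ be the distance from $A$ to $v$ when each arc $u\to u'$ has length $w(u,u')+\lambda_u$. Then $d=0$ on $A$, and $d(t)+\lambda_t\ge H$ for $t\in B$. The set

$$C^\circ=\{(v,\theta)\in V\times J_0:\ d(v)\le\theta<d(v)+\lambda_v\}$$

has at most $\Phi$ elements.

Consider a path from $A\times J_0$ that avoids $C^\circ$. Its first vertex $(v,\theta)$ satisfies $\theta\ge d(v)$. Whenever this inequality holds, avoiding $C^\circ$ forces $\theta\ge d(v)+\lambda_v$, so the inequality holds at the next vertex too. The path can therefore reach a copy of $t\in B$ only at a time at least $H$, which is outside $J_0$. Thus $C^\circ$ is a separator, and the claim follows.

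**Step 3: comparison of costs.** Since $c_Z\le c$, there is nothing to prove if $c_Z(A,B)\ge H$. Suppose $c_Z(A,B)<H$. Take an optimal $Z$-linking, with walks of weights $\ell_1,\dots,\ell_q$.

The $j$th walk has $H-\ell_j$ lifts to $D_{J_0}$, one for each starting time $0,\dots,H-1-\ell_j$. Every lift meets $C(A,B)$. Each vertex of $C(A,B)$ lies on at most one lift, because its projection lies in $Z$ and is visited at most once. Hence

$$qH-c_Z(A,B)\le|C(A,B)|\le\Phi .$$

In particular $\Phi>(q-1)H$. Since costs are nonnegative, the maximum defining $\Phi$ must be attained at $(A,B)$. Thus $\Phi=qH-c(A,B)$, and so $c(A,B)\le c_Z(A,B)$. ∎

**Tightness.** Split $S$ into pairs $A_i$ and $T$ into pairs $B_j$. For each $(i,j)$, take $H$ new layers $\{x_1,y_1\},\dots,\{x_H,y_H\}$. Add all arcs from $A_i$ to the first layer, from each layer to the next, and from the last layer to $B_j$. Give weight $1$ to the arcs entering a vertex $y_l$, and weight $0$ to the rest.

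Then $c(A_i,B_j)=H$, whereas $c_Z(A_i,B_j)<H$ if any of these $x_l$ is outside $Z$. So $Z$ must contain $H|S||T|/4$ nonterminals.

## 5. Proof of Theorem A

### Matrices and digraphs

We use the correspondence of Ingleton and Piff [IP], in the weighted form used in [FO, §7].

Let $M$ present $\mu$ with hidden columns $W$. Fix a basis $T$ of $\mu$, and put $S=E\setminus T$. Choose a minimum-weight matching of the rows with $T\cup W$, and index each row by its matched column. Subtract a constant from each row so that $M_{vv}=0$ for all $v\in T\cup W$. This preserves integrality.

Define a digraph $D$ on $E\sqcup W$ with an arc $u\to v$ of weight $M_{vu}$ whenever $u\ne v$ and this entry is finite. No arc enters $S$. There is no negative cycle, since one would improve the chosen matching.

Let $A\subseteq S$ and $B\subseteq T$ have equal size. In a matching of the rows with $(T\setminus B)\cup A\cup W$, the off-diagonal entries form a linking from $A$ onto $B$ together with disjoint cycles. Conversely, every such linking extends to a matching by diagonal entries. As cycles have nonnegative weight,

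$$\mu\big((T\setminus B)\cup A\big)-\mu(T)=c(A,B).\tag{3}$$

The construction is reversible. Any weighted digraph on $S\sqcup T\sqcup W$ with no negative cycle and no arc entering $S$ defines a matrix with zero diagonal. That matrix presents a valuated gammoid satisfying (3).

### The upper bounds

Part 1 is the case $\Delta=0$ of part 2. In that case the finite entries of the resulting matrix can all be replaced by $0$.

For part 2, start with an integral presentation and choose $T$ to minimize $\mu$. By (3), every finite value of $c$ lies in $[0,\Delta]$.

We first arrange nonnegative weights. Form $D^+$ by adding, for each $t\in T$, a vertex $t^+$ and an arc $t\to t^+$ of weight $0$. Let $T^+$ be the set of new vertices. Linkings onto subsets of $T$ correspond to linkings onto their copies in $T^+$, and we identify their cost functions.

Merging $S\cup T^+$ into a single vertex creates no negative cycle, since every $S$–$T$ path has nonnegative weight. So there is an integer potential $p$, constant on $S\cup T^+$, such that

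$$w(u,v)+p(u)-p(v)\ge0$$

on every arc. Use these as the weights of $D^+$. The weight of every walk from $S$ to $T^+$ is unchanged.

Apply Theorem C to $(D^+,S,T^+)$ twice:

- with all weights replaced by zero and $H=1$;
- with the actual weights and $H=\Delta$, omitting this application if $\Delta=0$.

Let $Z$ be the union of the resulting sets, and put $W'=Z\cap W$. Then

$$|W'|\le(\Delta+1)|S||T|=(\Delta+1)\,r(n-r).$$

By the first application, $c_Z$ is infinite wherever $c$ is. Wherever $c$ is finite we have $0\le c_Z\le c\le\Delta$, and the second application gives equality. Thus $c_Z=c$.

Now define a digraph $D'$ on $E\sqcup W'$. For $u\ne v$, include the arc $u\to v$ if $D$ has a $u$–$v$ path whose interior lies in $W\setminus W'$. Give the arc the least original weight of such a path. Then $D'$ has integer weights, no negative cycle, and no arc entering $S$. Let $c'$ be its linking cost function.

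Every linking in $D$ gives a linking in $D'$ of no greater weight. Every linking in $D'$ expands to a $Z$-linking in $D^+$ of the same weight. Hence $c_Z\le c'\le c$, and so $c'=c$. Every $r$-subset of $E$ has the form $(T\setminus B)\cup A$. By (3), the matrix of $D'$ is therefore an integral presentation of $\mu$ with hidden columns $W'$. ∎

### The lower bound

We use the digraph of Kratsch and Wahlström, reproduced in [HLW, §4]. Let $|T|=r$ and $|S|=n-r$. Choose disjoint pairs $A_1,\dots,A_p$ in $S$ and $B_1,\dots,B_q$ in $T$, where $p=\lfloor(n-r)/2\rfloor$ and $q=\lfloor r/2\rfloor$. For each $(i,j)$, add a vertex with in-neighbours $A_i$ and out-neighbours $B_j$. With zero weights, this digraph defines a gammoid $\mu$ through (3).

Take any presentation of $\mu$, with hidden columns $W$, and form its digraph using the basis $T$. By (3), for all $A\subseteq S$ and $B\subseteq T$, the two digraphs have the same maximum number of disjoint $A$–$B$ paths.

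In particular, a single vertex $z_{ij}$ separates $A_i$ from $B_j$ in the new digraph. It is not in $S$, since both vertices of $A_i$ reach $B_j$ and no arc enters $S$.

For $(i,j)\ne(i',j')$, let $m\in\{2,4\}$ be the size of $\{i,i'\}\times\{j,j'\}$. There are $m$ disjoint paths from $A_i\cup A_{i'}$ to $B_j\cup B_{j'}$. The $m$ corresponding vertices $z$ separate these two sets, so they are distinct. Thus all $pq$ vertices $z_{ij}$ are distinct elements of $T\cup W$, and $|W|\ge pq-r$. ∎

## 6. Proof of Theorem D

We regard an undirected graph as a digraph with arcs in both directions.

**Part 1.** Apply Theorem B to the line graph of $G$, taking both $S$ and $T$ to be the set of edges incident with terminals. An edge set separates two disjoint sets of terminals exactly when, in the line graph, it separates their sets of incident edges. The closest minimum separators together use at most $\kappa+(\kappa-1)\kappa=\kappa^2$ edges.

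**Part 2.** Let $T$ be the set of terminals. A *multiway cut* for disjoint sets $T_1,\dots,T_m\subseteq T$ is a vertex set meeting every path between two different $T_i$. Call a nonterminal *essential* if, for some such tuple, it lies in every minimum multiway cut.

If a nonterminal $v$ is not essential, make its neighbourhood a clique and delete $v$. The multiway cuts of the new graph are exactly those of the old graph that avoid $v$, so all minimum sizes are preserved. Repeat until every nonterminal is essential. It then suffices to show that any graph has at most $k^m$ essential vertices.

Let $v$ be essential for $T_1,\dots,T_m$, and let $C$ be a minimum multiway cut. Put $A_i=\bigcup_{j\ne i}T_j$. Every $A_i$–$C$ separator is a multiway cut, because a path between different parts has an end in $A_i$ and meets $C$.

We claim that for each $i$ there are $|C|+1$ disjoint paths from $A_i$ to $C\cup\{v'\}$ in $G+v'$. Otherwise some $C'$ with $|C'|\le|C|$ separates these sets. Then $C'\setminus\{v'\}$ is a multiway cut. By minimality $v'\notin C'$ and $C'$ is a minimum multiway cut, so $v\in C'$. An $A_i$–$C$ path avoiding $C'\setminus\{v\}$ would have to visit $v$. Its initial segment could then be redirected to $v'$, avoiding $C'$, which is impossible. So $C'\setminus\{v\}$ is an $A_i$–$C$ separator of size less than $|C|$, a contradiction.

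By the claim, Lemma 3 applied to $A_i$ gives a vector $a_i$ for each $i=2,\dots,m$. Reversing the paths for $i=1$, we can apply Lemma 4 with $B=A_1$ to obtain a vector $b$. Define

$$\tau_f=(Q_{T,f})^{\otimes(m-1)}\otimes R_{f,T}\in\mathcal O^{k^m},\qquad \varphi_v=a_2\otimes\dots\otimes a_m\otimes b .$$

Then

$$\varphi_v(\tau_f)=(Rb)_f\prod_{i=2}^m(a_iQ)_f .$$

This is $1$ for $f=v$ and $0$ for $f\in C\setminus\{v\}$. Now let $f\notin C$. If its component in $G-C$ meets some $T_i$ with $i\ge2$, then the component avoids $A_i$, so $(a_iQ)_f=0$. Otherwise the component avoids $A_1$, so $(Rb)_f\in\varepsilon\mathcal O$.

Thus (2) holds. The functionals $\varphi_v$ of the essential vertices are linearly independent, so there are at most $k^m$ of them. ∎

## 7. What remains open

Theorem A settles the order of magnitude for gammoids. For valuated gammoids it gives the same order when the presentation is integral and the spread is bounded. I have not proved a bound depending only on $n$ for arbitrary real weights.

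The example in Section 4 shows that no such bound can be obtained only by bypassing vertices. It does not exclude smaller presentations with different weights. Whether $O(r(n-r))$ hidden columns suffice for every valuated gammoid remains open.
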